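# Paths in the minimal spanning tree of a random planar map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the growth exponent of paths in the minimal spanning tree of a critical Boltzmann planar map with i.i.d. edge labels. When the boundary has length $2\ell$, the path joining two opposite boundary corners has expected length $\ell^{(1+\chi)/2+o(1)}$. Here $\chi$ is the Lyapunov exponent of an explicit functional of a self-similar Markov process, and we prove that $0.557<\chi\le 0.8$.

The starting point is the gasket decomposition of percolation clusters, applied at all percolation parameters simultaneously. It gives a linear evolution equation for the expected length, which we solve exactly by a Feynman–Kac formula for two independent particles.

## 1 Introduction

The minimal spanning tree is one of the basic objects of combinatorial probability. On the complete graph with $n$ vertices, its distances are of order $n^{1/3}$ and its scaling limit is known [1]. Much less is known in two dimensions. Subsequential scaling limits were studied by Aizenman, Burchard, Newman and Wilson [2]. Garban, Pete and Schramm [15] constructed the scaling limit on the triangular lattice and showed that its paths have dimension between $1+\varepsilon$ and $7/4$. Finding this dimension is an open problem; simulations give about $1.22$ [13, 18]. The difficulty is that a path of the tree depends on percolation at all near-critical parameters at once.

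On random planar maps, percolation at one fixed parameter is well understood thanks to the *gasket decomposition* of Borot, Bouttier and Guitter [8]. A cluster is a Boltzmann map, whose face weights count the ways of filling its holes. This was used for Bernoulli percolation by Bernardi, Curien and Miermont [5] and by Curien and Richier [14]. Albenque and Ménard [3] studied Ising clusters at every temperature by expressing these weights through a rationally parametrized disk function.

In this paper we apply the same idea to the whole increasing family of percolation clusters, and we obtain the path exponent of the minimal spanning tree on random planar maps. To our knowledge, this exponent had not been identified, or even shown to exist, on any Euclidean or random planar lattice.

### 1.1 Model studied in this work

Maps are planar and rooted, and may have loops and multiple edges. The *perimeter* of a map is the degree of its root face, whose boundary need not be simple.

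Let $\mathbf M_\ell$ be a random map of perimeter $2\ell$, sampled with probability proportional to $12^{-\#\text{edges}}$. This is the critical Boltzmann law. The map typically has of order $\ell^2$ edges, and its graph distances are of order $\ell^{1/2}$.

Give the edges independent uniform labels in $[0,1]$, and consider the spanning tree with minimal total label. Mark the root corner and the corner of the root face located $\ell$ steps further. We denote by $N_\ell$ the number of edges of the tree path between the two marked vertices.

### 1.2 Main results

Let $(X_t)_{t\ge1}$ be the Markov process with $X_t\in[4t^3,\infty)$ whose transitions are determined by

$$\mathbb E\Big[\frac1{\sigma^3-3t'\sigma^2+X_{t'}}\,\Big|\,X_t\Big]=\frac1{\sigma^3-3t\sigma^2+X_t},\qquad t\le t'<\sigma/2. \tag{1.1}$$

It is constructed in Section 4. Writing $x=r^2(r+3t)$ and $x'=r'^2(r'+3t)$ with $r,r'\ge t$, set

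$$u_t(x,x')=\frac{3(r^2-r'^2)}{x-x'}=\frac{3(r+r')}{r^2+rr'+r'^2+3t(r+r')}.$$

For two independent copies $X,X'$ started from $4$, define

$$a(K)=\mathbb E\exp\Big(2\int_1^K u_t(X_t,X'_t)\,dt\Big).$$

**Theorem 1.1.** *The limit $\chi=\lim_{K\to\infty}\log a(K)/\log K$ exists, and*
$$\mathbb E[N_\ell]=\ell^{(1+\chi)/2+o(1)}\qquad\text{as }\ell\to\infty.$$

**Theorem 1.2.** *We have*
$$0.557<8-\frac{27\sqrt3}{2\pi}\le\chi\le\frac45 .$$

In terms of the typical volume $n=\ell^2$, the expected length is $n^{\theta+o(1)}$ with $\theta=(1+\chi)/4\in(0.389,0.45]$. This is strictly larger than the exponent $1/4$ of geodesics. It also exceeds the exponent $3/8$ expected for distances inside a critical cluster, which should have volume $n^{7/8}$ and dimension $7/3$ (see [5]).

### 1.3 General strategy and organization of the paper

**Gasket decomposition.** The edges with label at most $p$ form a bond percolation, which is critical at $p=1/2$ [16]. If two vertices lie in the same cluster, then so does the tree path between them. In Section 2 we compute the face weights of the cluster for every $p$. We also introduce a Markov process due to Biane [7].

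**Enumerative results.** Removing the boundary edge with the largest label gives a linear differential equation in $p$. This step combines the reverse-delete algorithm with peeling [11]. The equation couples the two boundary arcs. The main observation of Section 3 is that a double divided difference turns it into an equation for two independent particles interacting through a positive potential. The result is reminiscent of Hessian formulas along the Polchinski flow [4].

**Asymptotics.** Section 4 treats the range $p<1/2$, where $\chi$ appears. Section 5 adds the range $p\ge1/2$ and proves Theorem 1.1. Section 6 proves Theorem 1.2.

### 1.4 Perspectives

We have no closed form for $\chi$. It is characterized by an explicit linear problem, as is the monochromatic three-arm exponent in recent work of Cai [12]. Our result concerns the first moment, and we conjecture that $\log N_\ell/\log\ell$ also converges in probability.

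We make no claim about Euclidean lattices. The tree depends on the measure carried by pivotal points, so there is no clear reason for the KPZ relation to apply.

Throughout, $c$ and $C$ are positive constants that may change from line to line, and $f[x,y]=(f(x)-f(y))/(x-y)$.

## 2 Preliminaries

### 2.1 The cluster is a Boltzmann map

We weight labelled maps by $g^{\#\text{edges}}$ times Lebesgue measure on the labels, where $g$ is for now a formal variable. A *$p$-disk* is a labelled map whose boundary edges all have label at most $p$. Its *cluster* is the connected submap of edges with label at most $p$ that contains the boundary.

Let $W_l(p)$ be the total weight of $p$-disks of perimeter $l$, with $W_0=1$. Set $\mathcal W_p(x)=\sum_{l\ge0}W_l(p)x^{-l-1}$.

**Proposition 2.1.** *The total weight of $p$-disks with a given labelled cluster $\mathfrak c$ is $g^{\#\text{edges of }\mathfrak c}\prod_f q_{\deg f}(p)$, where $f$ runs over the inner faces of $\mathfrak c$ and*
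$$V_p(x):=\sum_{k\ge1}q_k(p)x^{k-1}=\mathcal W_{1-p}(1-x). \tag{2.1}$$

*Proof.* This is the self-dual gasket decomposition (compare [9]). The faces of $\mathfrak c$ are filled independently. Consider a face of degree $k$ whose filling has $j$ half-edges attached to the contour. These half-edges have labels larger than $p$, and they can be distributed among the $k$ corners in $\binom{k+j-1}{j}$ ways.

Contract the contour to a vertex, take the dual map, and replace each label by one minus itself. The result is an arbitrary $(1-p)$-disk of perimeter $j$. Hence $q_k(p)=\sum_j\binom{k+j-1}{j}W_j(1-p)$, which is (2.1). ∎

### 2.2 Rational parametrization

In the rest of this section $g=1/12$. We use the time $\mu=(1-p)/p$, so that $\mu=1$ is critical and $\mu>1$ is subcritical. Put

$$G_\mu(y)=p\,\mathcal W_p(py),\qquad y_\mu=\frac{5+\mu}6,\qquad \zeta_\mu(s)=\frac{s^2}{1-s}-\frac{\mu s^2}{1+s}.$$

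**Lemma 2.2.** *With $s\to1$ as $y\to\infty$, we have*
$$y=y_\mu+\tfrac13\zeta_\mu(s),\qquad G_\mu(y)=2-\frac{4s^2}{1+s}. \tag{2.2}$$

*Proof.* For $\mu=0$, substitute (2.2) in Tutte's equation [17],
$$yG_0-1=gG_0^2+g\,\frac{4/3-G_0}{y-1}.$$

For general $\mu$, let $\kappa_j$ be the weight of maps with a simple boundary of length $j$. The root edge of a $p$-disk is either a bridge or lies on a simple boundary cycle. As in [10], this gives
$$x=\frac1{\mathcal W_p}+gp\,\mathcal W_p+\sum_j\kappa_jp^j\mathcal W_p^{j-1},\qquad\text{that is,}\qquad y=\frac1{G_\mu}+g(1+\mu)G_\mu+\sum_j\kappa_jG_\mu^{j-1}.$$
So the inverse function of $G_\mu$ is that of $G_0$ plus $g\mu$ times the identity. This is (2.2). ∎

We call $z=3(y_\mu-y)$ the *depth* of a point $y$ at time $\mu$. By (2.2), $G_0$ is the Stieltjes transform of a probability measure $\rho_0$ on $[-1/2,5/6]$. In terms of depth,
$$\rho_0(dz)=\frac4{3\pi}\,\frac{z^{3/2}\sqrt{4-z}}{1+2z}\,dz,\qquad 0\le z\le4. \tag{2.3}$$
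In particular $W_{2\ell}(1)\asymp(5/6)^{2\ell}\ell^{-5/2}$.

The relation between inverse functions says that $G_\mu$ is the Stieltjes transform of the free convolution $\rho_\mu$ of $\rho_0$ with the semicircle law of variance $g\mu$ (see [6]).

On $(0,1)$, the derivative $\zeta_\mu'(s)$ has the sign of $3s-s^3-2\frac{\mu-1}{\mu+1}$. Let $s_\mu$ be the minimizer of $\zeta_\mu$ on $[0,1)$, so that $s_\mu=0$ for $\mu\le1$. Put $\gamma_\mu=y_\mu+\zeta_\mu(s_\mu)/3$. The function $G_\mu$ is analytic along $(\gamma_\mu,\infty)$ and the moments of $\rho_\mu$ are nonnegative. By Pringsheim's theorem, $\rho_\mu$ is carried by $J_\mu=[-\gamma_\mu,\gamma_\mu]$.

Evaluating $\zeta_\mu$ at $(\mu-1)/4$ and at $1/4$ gives
$$-\zeta_\mu(s_\mu)\ge c(\mu-1)^3\quad(1\le\mu\le2),\qquad -\zeta_\mu(s_\mu)\ge c\mu\quad(\mu\ge2). \tag{2.4}$$
These are lower bounds on the depth of every point of $J_\mu$.

### 2.3 Biane's process

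We recall a construction from [7]. For $\mu\le\mu'$, let $\omega(w)=w-g(\mu'-\mu)G_{\mu'}(w)$. This function preserves the upper half-plane and satisfies $\omega(w)\sim w$ at infinity. Therefore
$$\int\frac{P_{\mu,\mu'}(y,dy')}{w-y'}=\frac1{\omega(w)-y}$$
defines a probability kernel.

The map $\omega$ preserves the parameter $s$ in (2.2). Hence the kernels compose, and $\rho_\mu P_{\mu,\mu'}=\rho_{\mu'}$. Since $\partial_\mu\omega=gG_\mu(\omega)$, their generator on polynomials is
$$\mathcal G_\mu f(y)=g\,\partial_y\int f[y,\lambda]\,\rho_\mu(d\lambda). \tag{2.5}$$

This operator lowers the degree and preserves nonnegativity of coefficients, so the kernels also preserve this nonnegativity. Thus the moments of $P_{\mu,\mu'}(y,\cdot)$ for $y\in J_\mu$ are dominated by those for $y=\gamma_\mu$. Another application of Pringsheim's theorem shows that the kernels map $J_\mu$ to $J_{\mu'}$.

Let $(Y_\mu)$ be the corresponding Markov process and let $Z_\mu\ge0$ be its depth. For $s\in(0,1)$,
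$$M^s_\mu=\frac1{\zeta_\mu(s)+Z_\mu}\quad\text{is a martingale as long as } s_\mu<s. \tag{2.6}$$
We work with a càdlàg version, which exists by (2.6). The range of (2.6) includes all $\mu\le1+s$. For $s\le1/2$ we will use the elementary bounds
$$\zeta_0(s)\asymp s^2,\qquad \zeta_\mu(s)\ge s^3\ \ (\mu\le1+s),\qquad \zeta_\mu(s)\le Cs^3\ \ (\mu\ge1-2s). \tag{2.7}$$

### 2.4 The potential

For $y,y'\in J_\mu$ with depths $z,z'$, define
$$U_\mu(z,z')=gp^2\,V_p[py,py'].$$

By (2.1), $V_p(py)=G_{1/\mu}\big(y_{1/\mu}+z/(3\mu)\big)/(1-p)$. This gives two expressions for $U_\mu$. First, by (2.2),
$$U_\mu(z,z')=\frac1{\mu(z-z')}\Big(\frac{r^2}{1+r}-\frac{r'^2}{1+r'}\Big),\qquad z=\frac{r^2\big((1+\mu)r+\mu-1\big)}{1-r^2}, \tag{2.8}$$
where $r\in[s_{1/\mu},1)$, and similarly for $r'$. Second, since $G_{1/\mu}$ is a Stieltjes transform,
$$U_\mu(z,z')=\int\frac{\pi_\mu(d\lambda)}{(z+\lambda)(z'+\lambda)}. \tag{2.9}$$
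Here $\pi_\mu$ is a positive measure of mass $3/4$, carried by $[\lambda_\mu,\infty)$ with $\lambda_\mu=-\mu\zeta_{1/\mu}(s_{1/\mu})\ge0$. By (2.4), $\lambda_\mu\ge c(1-\mu)^3$ for $\mu<1$.

In particular $U_\mu$ is positive and decreasing in both depths. For $\mu\ne1$, its power series in $(y,y')$ converges absolutely on $J_\mu^2$.

**Lemma 2.3.** *The following bounds hold on $J_\mu^2$.*

1. *For $\mu<1$:* $\ \dfrac2{1-\mu}\Big(1-C\dfrac{z+z'}{(1-\mu)^3}\Big)\le U_\mu(z,z')\le\dfrac2{1-\mu}+1$.
2. *For $1/2\le\mu\le2$:* $\ U_\mu(z,z')\le C/\big(|\mu-1|+(z\vee z')^{1/3}\big)$.
3. *For $\mu\ge2$:* $\ U_\mu(z,z')\le C\mu^{-2}$.

*Proof.* For $\mu<1$, depth $0$ corresponds to $r=\frac{1-\mu}{1+\mu}$, and (2.8) gives $U_\mu(0,0)=\frac2{1-\mu}+\frac1{1+\mu}$. The first item then follows from (2.9). The third follows from (2.9) and (2.4).

For the second item, suppose $z\ge z'$. Then $U_\mu(z,z')\le U_\mu(z,0)\le2r^2/z$, and $r\le C(z^{1/3}+|\mu-1|)$ by (2.8). This suffices when $z\ge c|\mu-1|^3$, which by (2.4) always holds for $\mu\ge1$. In the remaining case, use the first item. ∎

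## 3 Enumerative results

In Sections 3.1 and 3.2, $g$ is again a formal variable. All sums converge formally, because a map of perimeter $l$ has at least $l/2$ edges.

### 3.1 A differential equation

Consider $p$-disks with two marked boundary corners, which cut the boundary into arcs of lengths $L$ and $R$. Let $H_{L,R}(p)$ be their total weight, each disk being counted with the length of the tree path between the marked vertices. Thus
$$\mathbb E[N_\ell]=H_{\ell,\ell}(1)/W_{2\ell}(1)\qquad\text{at } g=1/12 .$$

Define linear forms by $\tau(x^l)=W_l(p)$ and $H(x^Ly^R)=H_{L,R}(p)$. We write $\tau_\lambda$ when $\tau$ acts on the variable $\lambda$, and we write $V$ for $V_p$. Introduce the operators

$$\mathcal Df(x)=\partial_x\,\tau_\lambda f[x,\lambda],\qquad \mathcal L=V(x)\partial_x+\mathcal D,$$

$$\mathcal Jf(x,y)=\tau_\lambda\frac{f(x,y)-f(\lambda,y)-f(x,\lambda)+f(\lambda,\lambda)}{(x-\lambda)(y-\lambda)},$$

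$$\nabla f(x,y)=\frac{f(x,x)-f(x,y)-f(y,x)+f(y,y)}{(x-y)^2},$$

and set $\mathcal K=\mathcal L_x+\mathcal L_y+2\mathcal J$.

**Proposition 3.1.** *We have*
$$\partial_pH(f)=gH(\mathcal Kf)+g\,(\tau\otimes\tau)(\nabla f), \tag{3.1}$$
$$\partial_p\tau(h)=g\,\tau(\mathcal Lh),\qquad \tau(xh)=gp\,\tau\big(Vh+\tau_\lambda h[x,\lambda]\big). \tag{3.2}$$

*Proof.* The derivative $\partial_pH_{L,R}$ counts disks whose largest boundary label equals $p$. Let $e$ be the edge carrying this label. The path depends only on the cluster, in which $e$ has the largest label. Remove $e$ from the cluster and apply Proposition 2.1. Besides the factor $g$ for the edge $e$, there are three cases.

- *The edge $e$ is not a bridge of the cluster.* Then it is not in the tree, and its removal merges an inner face of degree $k$ with the root face. For $e$ on the first arc, this contributes $L\sum_kq_kH_{L+k-2,R}$. The second arc is symmetric.
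- *The edge $e$ is a bridge with both sides on the same arc.* Its removal detaches a component of perimeter $l$ that the path does not visit. For the first arc, this contributes $\sum_l(L-l-1)W_lH_{L-l-2,R}$. The second arc is symmetric.
- *The edge $e$ is a bridge with one side on each arc.* The path consists of $e$ and of one tree path in each component. This contributes
$$\sum_{L_1+L_2=L-1}\ \sum_{R_1+R_2=R-1}\big(2H_{L_1,R_1}+W_{L_1+R_1}\big)W_{L_2+R_2}.$$

This is (3.1) for $f=x^Ly^R$. The same decomposition without the path length gives the first identity in (3.2). The second is Tutte's equation for the cluster, obtained by removing its root edge. ∎

### 3.2 Decoupling the two arcs

**Lemma 3.2.** *We have $\nabla\mathcal K=\big(\mathcal L_x+\mathcal L_y+2V[x,y]\big)\nabla$.*

*Proof.* Both sides vanish on antisymmetric polynomials and on polynomials in a single variable. It remains to treat $f=(x-y)^2F$ with $F$ symmetric, for which $\nabla f=-2F$.

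First,
$$\big(V(x)\partial_x+V(y)\partial_y\big)f=(x-y)^2\big(V(x)\partial_x+V(y)\partial_y+2V[x,y]\big)F.$$
Next, directly from the definitions,
$$\mathcal D_xf-(x-y)^2\mathcal D_xF=\tau_\lambda\frac{2(x-y)F(x,y)-(\lambda+x-2y)F(\lambda,y)}{x-\lambda},$$
$$2\mathcal Jf=2\tau_\lambda\frac{(x-y)^2F(x,y)-(\lambda-y)^2F(\lambda,y)-(x-\lambda)^2F(x,\lambda)}{(x-\lambda)(y-\lambda)}.$$
Add these two identities and the analogue of the first for $\mathcal D_y$. The terms in $F(x,y)$ cancel, and both $F(\lambda,y)$ and $F(x,\lambda)$ get coefficient $-1$. Hence
$$\mathcal Kf=(x-y)^2\big(\mathcal L_x+\mathcal L_y+2V[x,y]\big)F-\tau_\lambda F(\lambda,y)-\tau_\lambda F(x,\lambda).$$
The last two terms depend on one variable only, so $\nabla$ kills them. ∎

**Lemma 3.3.** *For all $\phi$ and $f$,*
$$(\partial_p\tau)(\phi f)+\tau\big(f\,(g\mathcal D\phi-x\phi'/p)\big)=g\,\tau(\phi\,\mathcal Lf).$$

*Proof.* Apply (3.2) with $h=\phi f$ in the first identity and $h=\phi'f$ in the second. The difference between the two sides becomes
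$$g\,\tau\big(\mathcal D(\phi f)-\phi\,\mathcal Df+f\,\mathcal D\phi-\tau_\lambda(\phi'f)[x,\lambda]\big).$$
Expanding, this equals
$$g\,\tau_x\tau_\lambda\frac{\phi'(x)f(x)+\phi'(\lambda)f(\lambda)-(f(x)+f(\lambda))\,\phi[x,\lambda]}{x-\lambda}.$$
The fraction is antisymmetric in $(x,\lambda)$, so the expression vanishes. ∎

Let $\Phi_p(x,y)$ be the series in $g,x,y$, with coefficients polynomial in $p$, determined by
$$\partial_p\Phi+\frac1p(x\partial_x+y\partial_y)\Phi=g\big(\mathcal D_x+\mathcal D_y+2V[x,y]\big)\Phi+g,\qquad\Phi_0=0. \tag{3.3}$$

**Proposition 3.4.** *We have $H(f)=(\tau\otimes\tau)(\Phi\,\nabla f)$.*

*Proof.* By (3.3) and Lemma 3.3 in each variable, the derivative in $p$ of the right-hand side is
$$g(\tau\otimes\tau)\big(\Phi\,(\mathcal L_x+\mathcal L_y+2V[x,y])\nabla f\big)+g(\tau\otimes\tau)(\nabla f).$$
By Lemma 3.2, the right-hand side therefore solves (3.1). It vanishes at $p=0$, as does $H$. Equation (3.1) determines its solution order by order in $g$. ∎

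As a check, Proposition 3.4 gives $H_{1,1}(1)=g+g^2+5g^3+(32+\frac16)g^4+\cdots$. This agrees with direct enumeration. The term $1/6$ comes from a digon containing a path of length two.

### 3.3 The Feynman–Kac formula

From now on $g=1/12$. Let $Y,Y'$ be independent copies of Biane's process, with depths $Z,Z'$. We abbreviate $U_\mu(Z_\mu,Z'_\mu)$ to $U_\mu$, and we set $d_\ell(y,y')=(y^\ell-y'^\ell)/(y-y')$.

**Theorem 3.5.** *If $Y_0$ and $Y_0'$ have law $\rho_0$, then*
$$H_{\ell,\ell}(1)=g\int_0^\infty\frac{d\mu}{(1+\mu)^2}\ \mathbb E\Big[d_\ell(Y_0,Y_0')^2\exp\Big(2\int_0^\mu U_{m}\,dm\Big)\Big].$$

*Proof.* We have $\nabla(x^\ell y^\ell)=d_\ell^2$. In terms of $\psi_\mu(y,y')=\Phi_p(py,py')$, equation (3.3) reads
$$-\partial_\mu\psi=\big(\mathcal G_\mu\otimes1+1\otimes\mathcal G_\mu+2U_\mu\big)\psi+\frac g{(1+\mu)^2},\qquad\psi_\infty=0,$$
with $\mathcal G_\mu$ as in (2.5).

Iterate the integral form of this equation, and group consecutive generators into transition operators. This expands $\psi_0$ in powers of $U$. All the series involved, including $d_\ell$ and the moments of $\rho_0$, have nonnegative coefficients. We may therefore set $g=1/12$ and rearrange the sums freely.

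Fix times $m_1<\dots<m_n$ different from $1$. Each $U_{m_i}$ is an absolutely convergent series on $J_{m_i}^2$. So, after multiplying by $d_\ell^2$ and applying $\tau\otimes\tau$, the corresponding term equals $\mathbb E\big[d_\ell(Y_0,Y'_0)^2\prod_i2U_{m_i}\big]$. Summing over $n$ and integrating over the times gives the exponential. ∎

Define
$$A_{\mu,\mu'}(z,z')=\mathbb E\Big[\exp\Big(2\int_\mu^{\mu'}U_m\,dm\Big)\,\Big|\,Z_\mu=z,\ Z'_\mu=z'\Big].$$
Theorem 3.5 and the third item of Lemma 2.3 give
$$\mathbb E[N_\ell]\asymp(6/5)^{2\ell}\,\ell^{5/2}\iint d_\ell^{\,2}\,A_{0,2}\ d\rho_0\,d\rho_0. \tag{3.4}$$

## 4 The subcritical regime

### 4.1 Scaling limit

**Lemma 4.1.** *Fix $1\le t\le t'$ and let $\delta\to0$. Suppose that $108\,\delta^{-3}z_\delta\to x$ and $108\,\delta^{-3}z_\delta'\to x'$.*

1. *Given $Z_{1+\delta t}=z_\delta$, the variable $108\,\delta^{-3}Z_{1+\delta t'}$ converges in law, and the limit satisfies (1.1).*
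2. *We have $\delta\,U_{1+\delta t}(z_\delta,z'_\delta)\to u_t(x,x')$.*

*Proof.* We have
$$108\,\delta^{-3}\zeta_{1+\delta t}(\delta\sigma/6)\to\sigma^3-3t\sigma^2,\qquad 6s_{1+\delta t}/\delta\to2t .$$
By (2.6), every vague subsequential limit satisfies (1.1). This identity determines the limit, and letting $\sigma\to\infty$ shows that it has mass one. The second item follows from (2.8), after rescaling $r$ by $\delta/6$. ∎

The kernels (1.1) clearly compose, so this constructs $X$. They are invariant under the scaling $(t,x)\mapsto(\lambda t,\lambda^3x)$.

Let $a_{t,t'}(x,x')$ be the analogue of $A_{\mu,\mu'}$ for $(X,X')$ and $u$, so that $a(K)=a_{1,K}(4,4)$. The rescaled potentials are uniformly bounded by Lemma 2.3. Expanding the exponential therefore gives
$$A_{1+\delta t,\,1+\delta t'}(z_\delta,z_\delta')\to a_{t,t'}(x,x'). \tag{4.1}$$

From (2.9) we inherit
$$0\le u_t\le u_t(4t^3,4t^3)=\frac2{3t},\qquad 2u_t(x,x')\le u_t(x,x)+u_t(x',x'). \tag{4.2}$$

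Finally, rescaling (1.1) shows that, from any starting point, $X_t/t^3$ converges in law as $t\to\infty$ to the probability measure $\nu$ given by
$$\int\frac{\nu(dx)}{\sigma^3-3\sigma^2+x}=\sigma^{-3}.$$
To invert this transform, parametrize $x\ge4$ by $v\in[0,\sqrt3)$. Then $x$, the associated value of $r$ at $t=1$, and the boundary value of $\sigma$ solving $\sigma^3-3\sigma^2=-x$ are
$$x=\frac{108(1+v^2)^2}{(3-v^2)^3},\qquad r=\frac{3(1+v^2)}{3-v^2},\qquad \sigma=\frac{6(1+iv)}{3-v^2}. \tag{4.3}$$
Stieltjes inversion gives
$$\nu(dv)=\frac{v^2(9+v^2)}{\pi(1+v^2)^2}\,dv. \tag{4.4}$$

### 4.2 Monotonicity

For $1<\mu\le2$ we have $J_\mu\subset(-2,2)$. Let $\mathcal C_\mu$ be the set of functions on $J_\mu^2$ given by convergent power series in $y+2$ and $y'+2$ with nonnegative coefficients. This set is stable under products, and its elements are nonincreasing in both depths.

**Lemma 4.2.** *Let $1<\mu\le\mu'\le2$. Then $A_{\mu,\mu'}\in\mathcal C_\mu$. Moreover, for $h\in\mathcal C_{\mu'}$ and any starting point at time $\mu$,*
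$$\mathbb E\Big[e^{2\int_\mu^{\mu'}U_m\,dm}\,h(Y_{\mu'},Y'_{\mu'})\Big]\ge A_{\mu,\mu'}\cdot\mathbb E\big[h(Y_{\mu'},Y'_{\mu'})\big].$$

*Proof.* By (2.9), $U_m\in\mathcal C_m$. The generator (2.5) preserves polynomials in $y+2$ with nonnegative coefficients, because the moments of $\lambda+2$ are nonnegative. So the two-particle transition operators preserve these classes. Expanding the exponential gives the first claim.

Each two-particle transition law $P$ is a product measure on $\mathbb R^2$. Harris's inequality thus gives $P(f_1f_2)\ge Pf_1\cdot Pf_2$ for $f_1,f_2$ in the class. In each term of the expansion, apply this at the successive times, starting from the last one. This separates $h$ from the factors $U$ and proves the second claim. ∎

### 4.3 The exponent

**Proposition 4.3.** *The limit $\chi$ exists and lies in $[0,4/3]$. Fix $\varepsilon>0$ and $K_0>0$. For $\delta$ small enough, $A_{1+\delta,2}\le\delta^{-\chi-\varepsilon}$ everywhere, and $A_{1+\delta,2}(z,z')\ge\delta^{-\chi+\varepsilon}$ whenever $z,z'\le K_0\delta^3$.*

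*Proof.* By Lemma 4.2 and (4.1), $a_{t,t'}$ is nonincreasing in both variables. The Markov property and scaling give $a(KK')\le a(K)a(K')$. Hence $\chi$ exists and $a(K)\ge K^\chi$. By (4.2), $\chi\le4/3$.

*Upper bound.* Cut $[1+\delta,2]$ at the times $1+K^j\delta$. On each piece, $A$ is maximal at the smallest possible depth. By (4.1), this maximum is at most $2a(K)$ as soon as $K^j\delta$ is below a threshold depending on $K$. The remaining pieces contribute a factor bounded in terms of $K$. So the growth exponent of $\sup A_{1+\delta,2}$ is at most $\log(2a(K))/\log K$. Let $K\to\infty$.

*Lower bound.* Fix $x_0>\max(4,108K_0)$. We first compare two starting points for $X$. By (1.1) and Stieltjes inversion, the law of $X_2$ given $X_1=x$ has density
$$\frac{|\operatorname{Im}\omega|}{\pi|\omega+x|^2}\qquad\text{at } x'\ge32,$$
where $\omega=-x'+3\sigma^2$ and $\sigma$ is the boundary value of the solution of $\sigma^3-6\sigma^2=-x'$.

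By (4.3) and scaling, $\omega$ is nonreal for $x'>32$, equals $16$ at $x'=32$, and tends to infinity with $x'$. The densities for $x=x_0$ and $x=4$ are therefore comparable. Since $u$ is bounded on the time interval $[1,2]$, we get
$$a_{1,K}(x_0,x_0)\ge c\,a(K)\ge cK^\chi,$$
with $c$ independent of $K\ge2$.

Let $b(\delta)$ be the value of $A_{1+\delta,2}$ when both depths equal $x_0\delta^3/108$. Apply Lemma 4.2 from this starting point, with $h=A_{1+K\delta,2}$. Using also the monotonicity of $h$, we obtain
$$b(\delta)\ge A_{1+\delta,1+K\delta}\cdot\mathbb P\big(Z_{1+K\delta}<x_0(K\delta)^3/108\big)^2\cdot b(K\delta).$$
By Lemma 4.1 and (4.1),
$$\liminf_{\delta\to0}\frac{b(\delta)}{b(K\delta)}\ge cK^\chi\,\mathbb P\big(X_K<x_0K^3\,\big|\,X_1=x_0\big)^2 .$$
The last probability tends to $\nu([4,x_0))>0$ as $K\to\infty$. So the right-hand side is at least $c'K^\chi$ for all large $K$. Iterating, and then letting $K\to\infty$, gives $b(\delta)\ge\delta^{-\chi+\varepsilon}$ for small $\delta$. Monotonicity extends this to smaller depths. ∎

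## 5 Paths in the Boltzmann map (proof of Theorem 1.1)

Fix $\varepsilon\in(0,1/2)$. Constants may now depend on $\varepsilon$. We write $M^s$ and $M'^s$ for the martingales (2.6) of the two particles. Their product is again a martingale.

### 5.1 Upper bound

Start from depths $z,z'>0$ at time $0$. For dyadic $s\le1/2$, let $B_s$ be the event that
$$|\mu-1|+(Z_\mu\vee Z'_\mu)^{1/3}\le s\quad\text{for some }\mu .$$
This event is determined by time $1+s$. On $B_s$, the product $M^sM'^s$ reaches $cs^{-6}$ by that time, by (2.7). Doob's inequality gives
$$\mathbb P(B_s)\le\frac{Cs^6}{(s^2+z)(s^2+z')} .$$
In particular, almost surely only finitely many of the $B_s$ occur.

Outside $B_{1/2}$, the potential is bounded on $[0,2]$. On $B_s\setminus B_{s/2}$, Lemma 2.3 gives
$$2\int_0^{1-s}U_\mu\,d\mu\le4\log(1/s)+C,\qquad \int_{1-s}^{1+s}U_\mu\,d\mu\le C .$$
Apply the Markov property at time $1+s$, and then Proposition 4.3. We obtain
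$$A_{0,2}(z,z')\le C\sum_{s}\frac{s^{2-\chi-\varepsilon}}{(s^2+z)(s^2+z')}, \tag{5.1}$$
where the contribution of the complement of $B_{1/2}$ has been absorbed in the term $s=1/2$.

On the support of $\rho_0$ we have $|y|\le\frac56e^{-cz}$. Writing $d_\ell=\sum_{i+j=\ell-1}y^iy'^j$, we get for $z\le z'$
$$|d_\ell|\le C(5/6)^\ell e^{-c\ell z}\min(\ell,1/z').$$
By (2.3),
$$\int\frac{e^{-c\ell z}}{s^2+z}\,\rho_0(dz)\le C\ell^{-5/2}\min(s^{-2},\ell),\qquad \int\frac{\min(\ell,1/z')^2}{s^2+z'}\,\rho_0(dz')\le C\min(s^{-1},\ell^{1/2}).$$
Inserting these bounds and (5.1) in (3.4), and using $\chi+\varepsilon<2$, yields
$$\mathbb E[N_\ell]\le C\sum_ss^{2-\chi-\varepsilon}\min(s^{-3},\ell^{3/2})\le C\ell^{(1+\chi+\varepsilon)/2}.$$

### 5.2 Lower bound

Let $s=\ell^{-1/2}$ and start from depths $z,z'\le s^2$. Let $\mathbb Q$ be the law with density
$$\frac{M^s_{1+s}M'^s_{1+s}}{M^s_0M'^s_0}$$
with respect to $\mathbb P$. By (2.7), this density is at most $Cs^{-2}$.

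For $\mu\le1+s$ and $s\le s'\le1/2$, the martingale property gives
$$\mathbb Q\Big[\frac{Z_\mu}{\zeta_\mu(s')+Z_\mu}\Big]\le\mathbb Q\Big[\frac{M_\mu^{s'}}{M_\mu^{s}}\Big]=\frac{M_0^{s'}}{M_0^s}\le C\frac{s^2}{s'^2}.$$
If moreover $\mu\ge1-2s'$, then (2.7) implies
$$\mathbb Q\big[\min(1,Z_\mu/s'^3)\big]\le Cs^2/s'^2. \tag{5.2}$$
The same bound holds for $Z'$.

We use (5.2) twice. First take $s'=(1-\mu)/2$ with $\mu\le1-2s$. The first item of Lemma 2.3 gives
$$\mathbb Q\Big[\int_0^{1-2s}\Big(\frac2{1-\mu}-U_\mu\Big)_+d\mu\Big]\le C\int_0^{1-2s}\frac{s^2\,d\mu}{(1-\mu)^3}\le C .$$
Then take $\mu=1+s$ and $s'=Ks$, with $K$ a large constant. By Markov's inequality, with $\mathbb Q$-probability at least $1/2$ we have both
$$2\int_0^{1-2s}U_\mu\,d\mu\ge4\log(1/s)-C\qquad\text{and}\qquad Z_{1+s}\vee Z'_{1+s}\le K^3s^3 .$$

This event has $\mathbb P$-probability at least $cs^2$. The Markov property at time $1+s$ and Proposition 4.3 then give
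$$A_{0,2}(z,z')\ge c\,s^2\cdot s^{-4}\cdot s^{-\chi+\varepsilon}=c\,\ell^{1+(\chi-\varepsilon)/2}.$$

The region $z,z'\le1/\ell$ has $\rho_0\otimes\rho_0$-measure of order $\ell^{-5}$, and $d_\ell^2\ge c\,\ell^2(5/6)^{2\ell}$ there. By (3.4),
$$\mathbb E[N_\ell]\ge c\,\ell^{(1+\chi-\varepsilon)/2}.$$
Since $\varepsilon$ is arbitrary, Theorem 1.1 follows. ∎

## 6 Bounds on the exponent (proof of Theorem 1.2)

### 6.1 Lower bound

By Jensen's inequality, scaling, and the convergence of $X_t/t^3$ to $\nu$,
$$\chi\ge2\iint u_1\,d\nu\,d\nu .$$
Use the symmetry of $u_1=3(r^2-r'^2)/(x-x')$, together with
$$\mathrm{p.v.}\int\frac{\nu(dx')}{x'-x}=\operatorname{Re}\sigma^{-3}.$$
With (4.3) and (4.4), this gives
$$\iint u_1\,d\nu\,d\nu=-6\int r^2\operatorname{Re}(\sigma^{-3})\,d\nu=\frac1{4\pi}\int_0^{\sqrt3}\frac{(3-v^2)(3v^2-1)\,v^2(9+v^2)}{(1+v^2)^3}\,dv .$$
With $b=1+v^2$, the integrand equals $-3b-5+120b^{-1}-240b^{-2}+128b^{-3}$. Its integral is $16\pi-27\sqrt3$. Hence
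$$\chi\ge8-\frac{27\sqrt3}{2\pi}.$$

### 6.2 Upper bound

By (4.2) and independence, it suffices to prove the one-particle estimate
$$\mathbb E\exp\Big(\int_1^Ku_t(X_t,X_t)\,dt\Big)\le5K^{2/5}. \tag{6.1}$$
We construct a supersolution. By scaling, all computations can be done at $t=1$. We use the variable $\xi=-x$, so that $\xi=-r^2(r+3)$ and $u_1(x,x)=2/(2+r)$.

Let $\sigma(w)$ be the solution of $\sigma^3-3\sigma^2=w$ that exceeds $2$ for $w>-4$. It is analytic off $(-\infty,-4]$. Put $G=-3\sigma^2$. Differentiating (1.1) shows that the generator $\mathcal G$ of $-X$ at time $1$ satisfies
$$\mathcal G\,(w-\xi)^{-1}=G(w)\,(w-\xi)^{-2}.$$

Consider
$$\varphi=8(2+r)(3+r)^{-3/2}.$$
As a function of $\xi$, it extends analytically to $\mathbb C\setminus[0,\infty)$, where it is $O(|\xi|^{-1/6})$ at infinity. Represent $\varphi$ by Cauchy's formula on a contour made of two rays surrounding $(-\infty,-4]$. Dynkin's formula then extends from the functions $(w-\xi)^{-1}$ to $\varphi$, with
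$$\mathcal G\varphi(\xi)=\frac1{2i\pi}\oint\frac{G(w)\varphi(w)}{(w-\xi)^2}\,dw .$$
The integral converges absolutely.

One root of $\sigma^3-3\sigma^2=w$ is $-r$. The other two have sum $3+r$ and squared difference $3(3+r)(1-r)$. Also, $w+4=(1-r)(2+r)^2$. It follows that
$$G\varphi=-\tfrac32(9-r^2)\,\varphi-12\sqrt{3(w+4)} .$$
The second term contributes nothing, as one sees by closing the contour to the right. The first term is analytic to the left of the contour. Therefore
$$\mathcal G\varphi=\partial_\xi\big(-\tfrac32(9-r^2)\varphi\big).$$

Extend $\varphi$ to all times by scale invariance, so that $\partial_t\varphi=-3\xi\,\partial_\xi\varphi$ at $t=1$. Using $d\xi/dr=-3r(r+2)$, we obtain
$$\big(\partial_t+\mathcal G+u_1(x,x)\big)\varphi=\frac{2r^2+5r+5}{4(2+r)^2}\,\varphi .$$

Now set $f=\varphi+3/4$, which takes values in $[3/4,15/4]$. The inequality
$$\big(\partial_t+\mathcal G+u_1(x,x)\big)f\le\tfrac25f$$
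is equivalent to $4(2r^2-7r-7)\le3(r-3)(3+r)^{3/2}$. With $k=\sqrt{3+r}\ge2$, it becomes
$$(k-2)\,(3k^4-2k^3-22k^2+32k+64)\ge0 .$$
The quartic factor is convex on $[2,\infty)$. At $k=2$ it has value $72$ and derivative $16$. So the inequality holds.

Consequently
$$t^{-2/5}f(t,X_t)\exp\Big(\int_1^tu_m(X_m,X_m)\,dm\Big)$$
is a supermartingale. This proves (6.1), and hence $\chi\le4/5$. ∎
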